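\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\title{Exact asymptotics of the entanglement entropy\\ for the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The reduced density matrix of the spin-1/2 antiferromagnetic Heisenberg chain, and its von Neumann entropy $S(n)$, have been evaluated exactly for sub-chains of up to $n=10$ sites. We treat arbitrarily long sub-chains and prove that $S(n)/\ln n\to1/3$. The proof starts from the vertex operator representation of the density matrix and the known low-temperature free energy. It assumes neither conformal invariance nor a continuum limit. The main tools are two inequalities for the entropy as a function of the inhomogeneous parameters.
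\end{abstract}

\section{Introduction}
We consider the infinite spin-1/2 XXZ chain
\begin{align}
\cH_{\rm XXZ}=\sum_j\left(S_j^xS_{j+1}^x+S_j^yS_{j+1}^y+\Delta S_j^zS_{j+1}^z\right).
\end{align}
Our subject is the isotropic point $\Delta=1$, where the ground state energy per site is $e_0=\frac14-\ln2$ \cite{Hulthen}. Let $\rho_n$ be the density matrix of $n$ consecutive spins in this ground state. Its entanglement entropy is
\begin{align}
S(n)=-\tr\rho_n\ln\rho_n .
\end{align}

Exact knowledge of $\rho_n$ has grown a few sites at a time. The energy $e_0$ determines $\rho_2$, and Takahashi's second-neighbor correlation function \cite{Taka77} determines $\rho_3$. For $\Delta>1$, Jimbo, Miki, Miwa and Nakayashiki expressed every matrix element as a trace of vertex operators, and hence as a multiple integral \cite{JMMN,JM}. The limit $\Delta\to1$ was taken in \cite{Nakayashiki,KIEU}, and the integrals were rederived from the Bethe ansatz in \cite{KMT}. Boos and Korepin found how to evaluate them \cite{BK}. Functional relations in the inhomogeneous parameters then gave $\rho_5$ \cite{BST}. Sato, Shiroishi and Takahashi obtained $\rho_6$, its eigenvalues and $S(n)$ for $n\le6$ \cite{SST}. Miwa and Smirnov reached $n=10$ by means of the fermionic basis \cite{MS}. A recent algebraic approach to short-distance correlations is given in \cite{Fukai}.

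The values found in \cite{SST,MS} lie close to the prediction
\begin{align}
S(n)\simeq\tfrac13\ln n+{\rm const}
\label{cft}
\end{align}
of conformal field theory \cite{HLW,VLRK,Korepin,CC}. On the lattice, (\ref{cft}) has been derived at the free-fermion point $\Delta=0$ \cite{JK}. For $\Delta>1$ the corner transfer matrix gives the entropy of a half-infinite chain, which diverges as one sixth of the logarithm of the correlation length when $\Delta\to1$ \cite{PKL,CC,Weston}. There the limit $n\to\infty$ is taken before $\Delta\to1$, so that $S(n)$ is not obtained. The height function of the related six-vertex model is now known to converge to the Gaussian free field \cite{DKLM}, but that theorem does not concern entropies. To our knowledge, the logarithmic law has not been derived for the Heisenberg chain itself.

The purpose of this paper is to supply such a derivation.

\medskip\noindent
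{\bf Theorem.} {\it As $n\to\infty$,}
\begin{align}
\frac13\ln n-\ln\ln n-O(1)\;\le\;S(n)\;\le\;\left(\frac13+o(1)\right)\ln n .
\label{main}
\end{align}

We rely on three published results about the model. They are quoted as they stand in the vertex operator and Bethe ansatz literature and are not rederived.
\begin{itemize}
\item[(I)] The algebraic properties of the vertex operators \cite{DFJMN,JM}, listed in section 2.
\item[(II)] The representation of $\rho_n$ as the limit $\Delta\to1$ of the trace formula \cite{JMMN,Nakayashiki,KIEU,KMT}, stated in (\ref{limit}). This is the density matrix evaluated in \cite{SST,MS}.
\item[(III)] The low-temperature free energy $e_0-T^2/3+o(T^2)$ \cite{Taka73,Klumper}. That is,
\begin{align}
p(\beta)\equiv\lim_{m\to\infty}\frac1m\ln\tr\exp\Big[-\beta\sum_{j=1}^{m-1}(\vec S_j\cdot\vec S_{j+1}-e_0)\Big]=\frac{1+o(1)}{3\beta}\qquad(\beta\to\infty).
\label{pressure}
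\end{align}
This is needed only for the upper bound.
\end{itemize}

As in \cite{BST,SST}, each site is given an inhomogeneous parameter, which we call its rapidity. We use the rapidities to compare entropies, without evaluating matrix elements. It turns out that $n$ sites of rapidity zero have nearly the same entropy as a much shorter sub-chain whose rapidities fill an interval of length $\frac2\pi\ln n$. Such a sub-chain carries entropy $\pi/6$ per unit rapidity. The product of these two numbers is $\frac13\ln n$.

The paper is organized as follows. Section 2 introduces the inhomogeneous density matrices. Section 3 proves the two inequalities by which they are compared. Section 4 derives (\ref{main}), and section 5 discusses what remains open. Two auxiliary statements are proved in the appendices.

\section{Inhomogeneous density matrices in terms of vertex operators}
Put $\Delta=\cosh\ep$ and $\ell=\pi/\ep$, where $\ell\ge4$ is an integer. Positive constants $C,c$ may change from line to line, but never depend on $\ep$. Every second spin is rotated by $\pi$ about the $z$ axis, which affects neither entropies nor (\ref{pressure}).

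Let $\cF=\cF_0\oplus\cF_1$ be the sum of the two level-one modules of $U_q(\widehat{sl}_2)$ with $q=-e^{-\ep}$, and let $K$ be $2\ep$ times the principal grading. On each $\cF_i$ the spectrum of $K$ is that of free fermions with levels $2\ep k$, $k=1,2,\ldots$. We write
\begin{align}
\rho=e^{-K}/\tr e^{-K},\qquad \Omega=\rho^{1/2},\qquad \bra Y\ket=\tr\rho Y .
\end{align}
Let $S_{\rm half}$ be the entropy of the normalized restriction of $\rho$ to either $\cF_i$. Replacing sums over $k$ by integrals gives
\begin{align}
S_{\rm half}=\frac{\pi\ell}{12}+O(1),\qquad \bra K^2\ket-\bra K\ket^2=\frac{\pi\ell}{12}+O(1).
\label{ctm}
\end{align}

The normalized type I vertex operators $\Phi_s(\mu):\cF_i\to\cF_{1-i}$, $s=\pm$, have spectral parameter $\zeta=e^{i\ep\mu}$. For a list $X=(\lam_1,\ldots,\lam_n)$ of real rapidities and $V=\mathbb C^2$, define
\begin{align}
\Phi_X=\sum_{s_1,\ldots,s_n} v_{s_1}\otimes\cdots\otimes v_{s_n}\otimes\Phi_{s_n}(\lam_n)\cdots\Phi_{s_1}(\lam_1):\ \cF\to V^{\otimes n}\otimes\cF .
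\end{align}
The following relations hold for real $\mu,\lam$ (see \cite{JM} or the summary in \cite{JKKKM}).
\begin{itemize}
\item Inversion and crossing relations
\begin{align}
\sum_s\Phi_s(\mu)^*\Phi_s(\mu)=1,\quad \Phi_s(\mu)\Phi_{s'}(\mu)^*=\delta_{ss'},\quad \Phi_s(\mu)^*=\Phi_{-s}(\mu-i).
\label{inv}
\end{align}
\item Homogeneity relation
\begin{align}
\Phi_s(\mu)=e^{i\mu K/2}\Phi_s(0)e^{-i\mu K/2},\qquad \Phi_s(\mu)\Omega=\Omega\,\Phi_s(\mu-i).
\label{hom}
\end{align}
\item Parity relation: on each $\cF_i$ one has $\Phi_s(\mu+\ell)=\pm s\,\Phi_s(\mu)$, the sign depending only on $i$.
\item Exchange relation
\begin{gather}
\Phi_{(\mu,\lam)}=\check R(\mu-\lam)\Phi_{(\lam,\mu)},\qquad
\check R(\mu)=\mathsf r(\mu)\begin{pmatrix}1&&&\\&\mathsf c&\mathsf b&\\&\mathsf b&\mathsf c&\\&&&1\end{pmatrix},
\label{exch}\\
\mathsf b=-\frac{\sin\ep\mu}{\sin\ep(\mu+i)},\qquad \mathsf c=\frac{\sin i\ep}{\sin\ep(\mu+i)}.\nonumber
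\end{gather}
Here $\mathsf r$ is an analytic phase with $\mathsf r(0)=\mathsf r(\mu)\mathsf r(-\mu)=1$, so that $\check R(\mu)$ is unitary and $\check R(0)=1$.
\end{itemize}
In Appendix A we check that the star in (\ref{inv}) is a Hilbert space adjoint. Thus $\Phi_X$ is unitary. By the three-lines theorem, $\|\Phi_s(\mu)\|\le1$ for $-1\le\im\mu\le0$. Relation (\ref{hom}) is the familiar statement that the corner transfer matrix is a lattice boost \cite{Thacker}.

For an operator $A$ on $V^{\otimes n}$ and a bounded operator $Y$ on $\cF$, put
\begin{align}
A[X]=\Phi_X^*(A\otimes1)\Phi_X,\qquad \tau_X(Y)=\Phi_X^*(1\otimes Y)\Phi_X .
\end{align}
The operators $A[X]$ form a matrix algebra $\cA_X$, and $\tr\rho_XA=\bra A[X]\ket$ defines the inhomogeneous density matrix $\rho_X$. Writing $0^n$ for a list of $n$ zeros, input (II) reads
\begin{align}
\rho_n=\lim_{\ep\to0}\rho_{0^n}.
\label{limit}
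\end{align}
We denote the entropy of $\rho_X$ by $S(X)$ and set $S(Y|X)=S(X\cup Y)-S(X)$. Unions are taken with multiplicities. The entropy has the following properties.
\begin{itemize}
\item Symmetry. By (\ref{exch}), $\cA_X$, $\tau_X$ and $S(X)$ do not depend on the order of $X$. By homogeneity and parity, $S(X)$ is invariant under a common shift of the rapidities and is $\ell$-periodic in each of them.
\item Mutual information formula. Relations (\ref{inv}) and (\ref{hom}) give $\sum_s\Phi_s\rho\,\Phi_s^*=\rho$. Hence $\bra\tau_X(Y)\ket=\bra Y\ket$, and tracing out a site at either end of $\rho_X$ deletes it from the list. Let $L$ be a system purifying $\rho$. Both $L$ and $L\otimes V^{\otimes n}$ have the entropy of $\rho$, so that
\begin{align}
S(X)=I(L:\cA_X).
\label{mi}
\end{align}
\item Monotonicity. By (\ref{mi}), $S(Y|X)$ is a conditional mutual information. Strong subadditivity therefore gives $0\le S(Y|X\cup Z)\le S(Y|X)$. In particular $S$ is increasing and subadditive, and
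\begin{align}
S(Y)\le S(X)+\sum_{y\in Y}S(y|X).
\label{chain}
\end{align}
\item Completeness. We show in Appendix A that
\begin{align}
\sup_XS(X)\ge2S_{\rm half}.
\label{complete}
\end{align}
\end{itemize}

\section{Locality and two entropy inequalities}
\subsection{Analyticity in the rapidities}
Let $A$ act on $r$ sites. We claim that $A[X]$ is holomorphic in norm on a polydisc around $X=0$, where it is bounded by $C_r\|A\|$, and that the radius depends only on $r$. Moreover its Taylor coefficients of degree $p$ belong to $\cA_{0^{r+p}}$.

By (\ref{exch}), $\Phi_{(X,0^k)}=\cR_k\Phi_{(0^k,X)}$, where $\cR_k$ is a product of $rk$ nearest-neighbor gates $\check R(\lam_j)$. Thus $A[X]=A_k[0^k,X]$ with $A_k=\cR_k^{-1}A\cR_k$. The phases $\mathsf r$ cancel, and $\|A_k\|\le C_r^k\|A\|$ for complex $|\lam_j|\le\frac12$. Since $\check R(0)=1$, each site added to the support costs a power of some $\lam_j$. The part of $A_k$ of degree $p$ therefore acts on the first $r+p$ sites, and it is independent of $k$ for $k\ge r+p$. By Cauchy's inequality its norm is at most $C_r^k(2\max|\lam_j|)^p\|A\|$. For small $\max|\lam_j|$ the series of the $k$-independent parts converges geometrically, and the remainder vanishes as $k\to\infty$. This proves the claim.

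By (\ref{hom}) the same analyticity holds around every real point $(t,\ldots,t)$. We fix $y_*\le\frac14$ smaller than the radii for $r=1,2$.

\subsection{Localization of a spin in a sub-chain}
For $|\im\mu|\le\frac12$ define
\begin{align}
\theta_X(\mu)=\prod_{\lam\in X+\ell\mathbb Z}\left|\tanh\frac\pi2(\mu-\lam)\right| .
\end{align}
Each factor is at most one. We show that for a one-site operator $u$ and $|\im\mu|\le y_*$ there is $\tilde u(\mu)\in\cA_X$ such that
\begin{align}
\|u[\mu]-\tilde u(\mu)\|\le C\|u\|\,\theta_X(\mu).
\label{loc}
\end{align}
For real $\mu$ the map $u\mapsto\tilde u(\mu)$ is unital and completely positive.

Take $u_\pm=\sigma^\pm$ and $u_0=(\frac12\cosh\ep)^{1/2}\sigma^z$. Multiplying out the $4\times4$ matrices gives
\begin{align}
\check R(\mu)^{-1}(u_a\otimes1)\check R(\mu)=(\cdots)\otimes1+\sum_{b=+,0,-}B^{ab}(\mu)\otimes u_b,
\end{align}
where, with $s_0=\sin\ep\mu$, $s_\pm=\sin\ep(\mu\pm i)$ and $g=i\sinh\ep\,\sqrt{2\cosh\ep}$,
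\begin{align}
B(\mu)=\frac{s_0}{s_+s_-}\begin{pmatrix}-\diag(s_-,s_+)&g\sigma^+&0\\-g\sigma^-&s_0&g\sigma^+\\0&-g\sigma^-&-\diag(s_+,s_-)\end{pmatrix}.
\end{align}
This is a form of the fused spin-1 Lax operator \cite{KRS}. On the line $\im\mu=\frac12$ we have $s_-=\bar s_0$ and $|s_0|^2+|g|^2=|s_+|^2$. Hence $B(\mu)$ is unitary on $\mathbb C^3\otimes V$ there.

Now move the site $\mu$ through all of $X$ by (\ref{exch}). We obtain
\begin{align}
u_a[\mu]=\tilde u_a(\mu)+\sum_bB_X^{ab}(\mu)[X]\;\tau_X(u_b[\mu]),\quad B_X(\mu)=B_1(\mu-\lam_1)\cdots B_n(\mu-\lam_n).
\label{through}
\end{align}
Here $\tilde u_a$ is the normalized partial trace over the moved site, which gives complete positivity. By section 3.1, (\ref{through}) persists for $|\im\mu|\le y_*$, and $\|u_b[\mu]\|\le C$ there.

Each $B_X^{ab}$ is holomorphic and bounded in the strip $|\im\mu|\le\frac12$, and it vanishes on $X+\ell\mathbb Z$ with multiplicities. Its norm is at most one on the upper edge. The same holds on the lower edge, because $B_X^{ab}(\mu)^*=B_X^{-a,-b}(\bar\mu)$. The factors $\tanh\frac\pi2(\mu-\lam)$ have modulus one on both edges. Dividing by any finite number of them and applying the maximum principle, we find $\|B_X^{ab}(\mu)\|\le\theta_X(\mu)$. This proves (\ref{loc}).

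\subsection{Replacement inequality}
For a real rapidity $y$ and any lists $X,Z$,
\begin{align}
S(y|Z)\le S(X|Z)+C\sqrt{\theta_X(y)} .
\label{replace}
\end{align}
To see this, consider two states of $L$, the sub-chain $Z$ and one further spin. In the first the spin observable $u$ is represented by $\tau_Z(u[y])$, and in the second by $\tau_Z(\tilde u(y))$. By (\ref{loc}) their trace distance is at most $C\theta_X(y)$. The mutual information of $L$ and the spin, conditioned on $Z$, equals $S(y|Z)$ in the first state. In the second the spin is the output of a channel acting on the sub-chain $X$, so this quantity is at most $S(X|Z)$. The Alicki--Fannes bound \cite{AF,Winter} involves only the dimension of the spin, and it gives (\ref{replace}).

\subsection{Screening inequality}
For an interval $I$ and a positive integer $N$, let $G_N(I)=I\cap N^{-1}\mathbb Z$. There is a constant $N_0$ with the following property. If $\Lam\ge1$, $N\ge N_0\Lam$ and $[y-\Lam,y+\Lam]\subset I+\ell\mathbb Z$, then for every $0<\gamma<\pi$
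\begin{align}
S(y\,|\,G_N(I))\le C_\gamma e^{-\gamma\Lam}.
\label{screen}
\end{align}

The proof uses the resolvent formula for relative entropy \cite{OP}. Hollands \cite{Hollands} showed that little relative entropy is lost on restriction to a subalgebra if the perturbing unitary stays in that subalgebra for a long modular time. We need a version in which it stays there only approximately, and we need the rate $\pi$.

Shift the rapidities so that $y=0$, and call the shifted grid $X$. At least $N$ factors of $\theta_X$ are bounded away from one, so
\begin{align}
\theta_X(\mu)\le e^{-cN_0\Lam}\qquad(|\re\mu|\le\Lam,\ |\im\mu|\le y_*).
\label{small}
\end{align}

We first reduce the problem to a unitary perturbation. Let $\cM$ be the algebra of all bounded operators on $\cF$, and let $\cB=\cA_{0\cup X}$. Let $\omega=\bra\cdot\ket$. Let $\omega_0,\ldots,\omega_3$ be its conjugates by the identity and the three Pauli matrices at the site of rapidity $0$, and let $\bar\omega$ be their average. In $\bar\omega$ that site is completely mixed and decoupled. Hence the entropy difference $\chi=S(\bar\omega)-S(\omega)$ equals $\ln2$ on $\cM$ and $\ln2-S(0|X)$ on $\cB$. On either algebra Donald's identity \cite{OP} reads
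\begin{align}
\frac14\sum_aD(\omega_a\|\omega)=\chi+D(\bar\omega\|\omega),
\end{align}
where $D$ is the relative entropy. The last term decreases under restriction. Therefore
\begin{align}
S(0|X)\le\frac14\sum_{a=1}^3\left[D_\cM(\omega_a\|\omega)-D_\cB(\omega_a\|\omega)\right].
\label{donald}
\end{align}

Fix one Pauli matrix $\sigma$. We work with Hilbert--Schmidt operators on $\cF$, with scalar product $(\xi,\xi')=\tr\xi^*\xi'$. Let $\Gamma=\rho(\cdot)\rho^{-1}$ be the modular operator, and let $\xi=\sigma[0]\Omega$. Then
\begin{align}
D_\cM=-(\xi,\ln\Gamma\,\xi),\qquad \|\Gamma^{1/2}Y\Omega\|=\|Y^*\Omega\|,\qquad \Gamma^{-z}\xi=\sigma[-2iz]\Omega .
\label{modular}
\end{align}
The last formula holds for $|\re z|\le\alpha\equiv y_*/2$. In particular $\|\Gamma^{-\alpha}\xi\|\le C$.

The modular operator of $\cB$ is defined by restricting the quadratic form of $\Gamma$ to $\cB\Omega$. We use $-\ln x=\int_0^\infty[(x+\kappa)^{-1}-(1+\kappa)^{-1}]d\kappa$ and the variational formula for an inverse. The bracket in (\ref{donald}) becomes
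\begin{align}
\int_0^\infty d(\kappa)\,d\kappa,\qquad d(\kappa)=\inf_{Y\in\cB}\left\|(\Gamma+\kappa)^{1/2}\left[(\Gamma+\kappa)^{-1}\xi-Y\Omega\right]\right\|^2 .
\label{defect}
\end{align}

Next we construct a trial operator. Choose $\gamma'\in(\gamma,\pi)$, put $t_0=\gamma'\Lam/2\pi$, and define
\begin{align}
w(z)=\frac1{\sqrt\pi}\int_{-t_0}^{t_0}e^{(z-it)^2}dt,\qquad f(x)=\frac1{2i}\int_{\re z=\alpha}\frac{w(z)\,x^{-z}}{\sin\pi z}\,dz .
\end{align}
For $t_0=\infty$ these would be $w=1$ and $f=1/(1+x)$. In the strip $-\frac12\le\re z\le\frac32$ we have $|1-w(z)|\le C\int_{|t|>t_0}e^{-(\im z-t)^2}dt$. In the integral for $1/(1+x)-f(x)$, move the contour to $\re z=-\frac12$ if $x\le1$ and to $\re z=\frac32$ if $x>1$. On these lines $|\sin\pi z|=\cosh(\pi\im z)$. The residues contain $1-w(0)$ or $1-w(1)$, which are $O(e^{-t_0^2})$. Hence
\begin{align}
|1-(1+x)f(x)|\le Ce^{-\pi t_0}\qquad(x>0).
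\label{relerr}
\end{align}

By (\ref{modular}), $\kappa^{-1}f(\Gamma/\kappa)\xi=O_\kappa\Omega$ with
\begin{align}
O_\kappa=\frac1{2i}\int_{\re z=\alpha}\frac{w(z)\,\kappa^{z-1}}{\sin\pi z}\,\sigma[-2iz]\,dz .
\end{align}
Restrict this integral to $|\im z|\le\Lam/2$ and replace $\sigma[\,\cdot\,]$ by $\tilde\sigma(\cdot)$. The result is an operator $Y_\kappa\in\cB$. By (\ref{loc}) and (\ref{small}),
\begin{align}
\|O_\kappa-Y_\kappa\|\le C\kappa^{\alpha-1}\vartheta,\qquad\vartheta=e^{-cN_0\Lam}+e^{-(\Lam/2-t_0)^2}.
\end{align}
Together with (\ref{modular}) and (\ref{relerr}) this yields
\begin{align}
d(\kappa)\le Ce^{-\gamma'\Lam}\left(\xi,(\Gamma+\kappa)^{-1}\xi\right)+C(1+\kappa)\kappa^{2\alpha-2}\vartheta^2 .
\label{middle}
\end{align}

Finally put $\Lam_1=2\Lam/\alpha$ and split the integral (\ref{defect}) into three parts.
\begin{itemize}
\item For $\kappa<e^{-\Lam_1}$ take $Y=0$. This part is at most $(\xi,\ln(1+e^{-\Lam_1}\Gamma^{-1})\xi)\le Ce^{-2\alpha\Lam_1}\|\Gamma^{-\alpha}\xi\|^2\le Ce^{-4\Lam}$.
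\item For $\kappa>e^{\Lam_1}$ take $Y=\sigma[0]/\kappa$. Then $d(\kappa)\le\kappa^{-2}$, and this part is at most $e^{-\Lam_1}$.
\item By (\ref{middle}) the remaining part is at most $C\Lam_1e^{-\gamma'\Lam}+Ce^{\Lam_1}\vartheta^2$.
\end{itemize}
If $N_0$ is a sufficiently large constant, the sum is at most $C_\gamma e^{-\gamma\Lam}$. This proves (\ref{screen}).

\section{Asymptotic behavior of the entanglement entropy}
\subsection{Lower bound}
Let $X_N=G_N([0,\ell))$ be the grid on a full period, with $N\ge N_0$. By (\ref{screen}), $S(y|X_N)\le Ce^{-N/N_0}$ for every $y$. Hence (\ref{chain}) gives
\begin{align}
S(X_{2N})\le S(X_N)+C\ell Ne^{-N/N_0},\qquad \lim_{k\to\infty}S(X_{2^kN})=\sup_YS(Y).
\end{align}
Summing over the doublings and using (\ref{complete}), we obtain
\begin{align}
S(X_N)\ge2S_{\rm half}-C\ell e^{-cN}.
\end{align}

Now take a large integer $\Lam$ and let $Y=G_\Lam([-\Lam,\Lam))$. The grid $X_\Lam$ is covered by $\lceil\ell/2\Lam\rceil$ translates of $Y$. Subadditivity and (\ref{ctm}) imply
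\begin{align}
\liminf_{\ep\to0}S(Y)\ge2\Lam\left(\frac\pi6-Ce^{-c\Lam}\right)\ge\frac\pi3\Lam-C .
\label{gridlow}
\end{align}

Put $r=\lceil\Lam e^{\pi\Lam}\rceil$. Since $\tanh x\le\exp(-2e^{-2x})$ for $x\ge0$, we have $\theta_{0^r}(y)\le e^{-2\Lam}$ for $y\in Y$. Using (\ref{replace}), we replace the $2\Lam^2$ points of $Y$ one after another by copies of $0^r$. The result is
\begin{align}
S(Y)\le S(0^n)+C\Lam^2e^{-\Lam}\qquad\text{for } n\ge2\Lam^2r .
\label{compare}
\end{align}
For given $n$, the largest admissible $\Lam$ satisfies $\pi\Lam\ge\ln n-3\ln\ln n-C$. Letting $\ep\to0$ in (\ref{compare}) and using (\ref{limit}) and (\ref{gridlow}), we obtain the lower bound in (\ref{main}).

\subsection{Equally spaced rapidities and the thermal entropy}
For the upper bound we need a converse of (\ref{gridlow}). The state $\rho_{(\delta,2\delta,\ldots,m\delta)}$ is translation invariant, because a translation shifts all rapidities equally. It is a lattice analogue of the vacuum on a spacelike hyperbola, which is known to look thermal in field theory \cite{BD}. This suggests bounding its entropy through its energy.

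Define the bond energy
\begin{align}
h=\frac i2\check R'(0)=\frac{\ep}{\sinh\ep}\left(-S^x_1S^x_2-S^y_1S^y_2+\Delta S^z_1S^z_2\right)+{\rm const},
\end{align}
and let $\cH_m=\sum_{x=1}^{m-1}h_x$, where $h_x$ acts on the sites $x,x+1$. In Appendix B we show that $\tr\rho_{(0,0)}h=0$. Thus $h$ tends to the rotated form of $\vec S_1\cdot\vec S_2-e_0$ as $\ep\to0$.

We also prove the following energy estimate there. For every $\eta>0$, along a sequence $\ep\to0$, and for all $m$ and all sufficiently small $\delta$, there is a unitary $U$ on $V^{\otimes m}$ with
\begin{align}
\tr\left[\rho_{(\delta,\ldots,m\delta)}\,U^*\cH_mU\right]\le m\left[\left(\frac{\pi^2}{48}+\eta\right)\delta^2+C_\eta\delta^3\right]+C_\eta .
\label{energy}
\end{align}
The range of $\delta$ depends only on $\eta$. From now on $\ep\to0$ along this sequence.

The entropy is unchanged by $U$, so the Gibbs variational principle gives
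\begin{align}
S(\delta,\ldots,m\delta)\le\beta\tr\left[\rho_{(\delta,\ldots,m\delta)}U^*\cH_mU\right]+\ln\tr e^{-\beta\cH_m}.
\end{align}
In the limit $\ep\to0$ the last term is at most $mp(\beta)+C\beta$, as one sees by cutting a long chain into pieces of length $m$. We choose $\delta=1/N$ and $\beta=4/(\pi\delta)$. By (\ref{energy}) and (\ref{pressure}), each of the two terms contributes $\pi m\delta/12$ to leading order. Therefore, for $N$ large in terms of $\eta$,
\begin{align}
\limsup_{\ep\to0}S(G_N(I))\le\left(\frac\pi6+2\eta\right)|I|+C_\eta N .
\label{gridup}
\end{align}

\subsection{Upper bound}
Fix $2<\gamma<\pi$ and put $\Lam=\gamma^{-1}\ln n$ and $\Lam'=\ln\Lam$. We use the two grids
\begin{align}
X=G_{\lceil N_0\Lam\rceil}([-\Lam,\Lam]),\qquad X'=G_{\lceil N_0\Lam'\rceil}([-\Lam-\Lam',\Lam+\Lam']).
\end{align}
The first has $O(\Lam^2)$ points. By (\ref{chain}) and (\ref{screen}),
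\begin{align}
S(0^n)\le S(X)+C_\gamma ne^{-\gamma\Lam},\qquad S(X)\le S(X')+C_\gamma\Lam^2e^{-\gamma\Lam'} .
\end{align}
Both error terms are bounded. The density of $X'$ is only $O(\ln\Lam)$, so (\ref{gridup}) and (\ref{limit}) give
\begin{align}
S(n)\le\left(\frac\pi6+2\eta\right)\frac2\gamma\ln n+O(\ln\ln n).
\end{align}
Since $\eta>0$ and $\gamma<\pi$ are arbitrary, the upper bound in (\ref{main}) follows.

\section{Summary and discussion}
Starting from (I)--(III), we have shown that the entanglement entropy of the Heisenberg chain satisfies $S(n)\sim\frac13\ln n$. This is the law against which the exact values for $n\le6$ in \cite{SST} and $n\le10$ in \cite{MS} were compared. The lower bound comes from the corner transfer matrix and the upper bound from the specific heat. The replacement and screening inequalities connect both to a finite homogeneous sub-chain.

The two-site formula of \cite{SST} illustrates the size of the constant in (\ref{energy}). At rapidity difference $\delta$ it gives the bond energy $[\frac34\zeta(3)-\ln2]\,\delta^2\approx0.2084\,\delta^2$, whereas $\pi^2/48\approx0.2056$. Thus the choice $U=1$ would already lead to the coefficient $0.3356$. The analysis of Appendix B removes the remaining excess.

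We have not shown that $S(n)-\frac13\ln n$ converges, and our upper bound has no explicit rate. We also have not treated $|\Delta|<1$, which cannot be reached as a limit of the massive regime.

\appendix
\renewcommand{\thesection}{Appendix \Alph{section}}
\renewcommand{\thesubsection}{\Alph{section}.\arabic{subsection}}
\renewcommand{\theequation}{\Alph{section}.\arabic{equation}}

\section{Unitarity and completeness}
Up to normalization, the vertex operators are the unique solution of \cite{JM}
\begin{align}
&\Phi_+f_1=q^{-1}f_1\Phi_+,\qquad \Phi_-f_1=qf_1\Phi_-+\zeta^{-1}\Phi_+,\qquad t_1\Phi_\pm t_1^{-1}=q^{\mp1}\Phi_\pm,\nonumber\\
&\Phi_-e_1=e_1\Phi_-,\qquad \Phi_+e_1=e_1\Phi_++\zeta t_1\Phi_-,
\label{intertwine}
\end{align}
and of the same relations for $e_0,f_0,t_0$ with $+$ and $-$ interchanged. Here $e_j,f_j,t_j$ are the Chevalley generators. If $|0\ket,|1\ket$ are the highest weight vectors, then $\bra1|\Phi_-|0\ket=\bra0|\Phi_+|1\ket$ is a positive constant.

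We give $\cF$ Kashiwara's form, for which $t_j^*=t_j$ and $f_j^*=qt_j^{-1}e_j$. On each weight space it is nondegenerate for $-1<q<0$ and positive near $q=0$ \cite{Kashiwara}, hence positive definite. For $|\zeta|=1$, the adjoints of (\ref{intertwine}) say that $(\Phi_-^*,\Phi_+^*)$ obeys the relations of $(\Phi_+,\Phi_-)$ with $\zeta$ replaced by $-\zeta/q$. Uniqueness and the normalization show that the adjoint of $\Phi_s(\mu)$ is $\Phi_{-s}(\mu-i)$, as claimed.

The first line of (\ref{intertwine}) also shows that the vectors obtained from $|0\ket,|1\ket$ by Fourier modes of $\Phi_\pm$ span a space invariant under $f_0,f_1$. Hence $|i\ket$ generates $\cF_i$ under products of an even number of modes.

To prove (\ref{complete}), we show that the algebras $\cA_X$ together act irreducibly on each $\cF_i$. Their commutant is $\cC=\bigcap_X\tau_X(\cM)$. It is invariant under the modular group $\mathrm{Ad}\,e^{itK}$, which is therefore also the modular group of $\bra\cdot\ket$ on $\cC$. The maps $\tau_\lam$ commute and are injective, so each restricts to an automorphism of $\cC$. This automorphism preserves the state and hence commutes with the modular group. By (\ref{hom}) it is then independent of $\lam$, and we call it $\tau$.

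For $Y\in\cC$ we thus have $\Phi_s(\lam)\tau(Y)=Y\Phi_s(\lam)$ for all $\lam$. This holds for each Fourier mode, and so for $\Phi_s(\lam)^*$ by crossing. It follows that $Y=\sum_sY\Phi_s^*\Phi_s=\tau^2(Y)$. Hence $Y$ commutes with every product of two modes. Suppose that $Y$ is supported on $\cF_i$. Taking homogeneous components, and adjoints if necessary, we may assume that $Y$ does not raise the degree. Then $Y|i\ket$ is a multiple of $|i\ket$, and $Y$ is a scalar on $\cF_i$.

Formula (\ref{mi}) holds in each sector separately. By irreducibility and the martingale property of relative entropy \cite{OP}, its right-hand side increases to $2S_{\rm half}$ as $X$ grows. Since $\rho_X$ is the average of the density matrices of the two sectors, concavity of the entropy gives (\ref{complete}).

\section{Proof of the energy estimate}
The idea is to express the energy through the spectral measure of the vector
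\begin{align}
\varphi=(K-\bra K\ket)\Omega,
\end{align}
whose norm is known from (\ref{ctm}). The unitary $U$ is chosen to remove the high-energy part of this measure.

\subsection{Translation operators}
On Hilbert--Schmidt operators define
\begin{align}
T(\mu)\xi=\sum_s\Phi_{-s}(\mu-i)\,\xi\,\Phi_s(\mu-i),\qquad0\le\im\mu\le1 .
\end{align}
By (\ref{inv}), $T(\mu)$ is unitary on both edges of the strip. It is therefore a contraction inside. For real $\mu$ we have $T(\mu)Y\Omega=\tau_\mu(Y)\Omega$, so these operators commute.

Shift $\lam_1,\ldots,\lam_j$ simultaneously. By (\ref{hom}) the corresponding derivative of $\Phi_X\Omega$ is $\frac i2\Phi_X[T(\lam_1)\cdots T(\lam_j)-1]\varphi$. Taking differences, we find
\begin{align}
\partial_{\lam_j}\Phi_X\Omega=-\frac i2\,\Phi_X\,T(\lam_1)\cdots T(\lam_{j-1})\,(1-T(\lam_j))\,\varphi .
\label{deriv}
\end{align}
Apply (\ref{exch}) to $\Omega$ and differentiate with respect to $\mu$. This gives
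\begin{align}
(1-T(\mu))(1-T(\lam))\varphi=4\,h(\mu-\lam)[\mu,\lam]\,\Omega,\qquad h(\mu)=\frac i2\check R'(\mu)\check R(\mu)^{-1}.
\label{twobody}
\end{align}
The function $h(\mu)$ is even and $h(0)=h$. Up to a scalar, its eigenvalues are $0$ and $-\frac12\ep\sinh\ep/(\cosh\ep\pm\cos\ep\mu)$. The left-hand side of (\ref{twobody}) is orthogonal to $\Omega$, so the scalar is fixed by $\tr\rho_{(\mu,\lam)}h(\mu-\lam)=0$. Writing $|\mu|_\ell$ for the distance from $\mu$ to $\ell\mathbb Z$, we conclude that
\begin{align}
\|(1-T(\mu))(1-T(\lam))\varphi\|\le\frac C{1+|\mu-\lam|_\ell^2}.
\label{decay}
\end{align}

By the spectral theorem, the cyclic subspace of $\varphi$ under the $T(\mu)^{\pm1}$ is a space $L^2(M)$. In it $\varphi$ is the constant function $1$ and $T(\mu)$ acts by multiplication. At almost every point, $T(\mu)$ is a holomorphic and $\ell$-periodic function of $\mu$, bounded by one in the strip. Conjugation by $e^{itK/2}$ fixes $\varphi$ and shifts $\mu$ by $t$. Thus $M$ is invariant under shifts of this function.

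By section 3.1, (\ref{twobody}) is holomorphic within distance $y_*$ of every real point $(t,t)$. Hence almost everywhere $T(\mu)$ continues to $|\im\mu|<y_*$. It has no zeros there, because $T(\mu)\overline{T(\bar\mu)}=1$. We may write $T(\mu)=e^{iP(\mu)}$, where $P$ is real on the real axis and $\im P\ge0$ above it. Expand $\im P$ on a half circle in a sine series and use $|\sin2\phi|\le2\sin\phi$. The result is
\begin{align}
P'(\mu)\ge0,\qquad|P''(\mu)|\le CP'(\mu)\qquad(\mu\in\mathbb R).
\label{harnack}
\end{align}

We abbreviate $T=T(0)$, $P_0=P(0)$ and $H=P'(0)/2$. Shift invariance makes $\int e^{ijP(\mu)}dM$ independent of $\mu$, and so
\begin{align}
\int He^{ijP_0}\,dM=0\qquad(j\in\mathbb Z,\ j\ne0).
\label{equi}
\end{align}
The differentiation is justified by (\ref{harnack}) and (\ref{moments}) below.

\subsection{Expansion of the energy}
We identify an operator $A$ on $r$ sites with $A[0^r]$ and call it local. Let $\cH=\sum_{x\ge1}h_x$. The first-order term in section 3.1 is $\partial_\mu\tau_\mu(A)|_{\mu=0}=2i[\cH,\tau_0(A)]$. Hence $[\cH,A]\Omega=HA\Omega$ whenever $A$ is local, acts trivially on the first site, and has $A\Omega\in L^2(M)$.

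The mixed derivative of (\ref{twobody}) at the origin gives $H^2T^2\varphi=\Pi\Omega$, where $\Pi$ is Hermitian, acts on four sites and has $\|\Pi\|\le C$. We translate $\Pi$ and commute it $p$ times with $\cH$. Each commutator adds at most two sites, so
\begin{align}
\|H^{p+2}\varphi\|\le C^{p+1}p! .
\label{moments}
\end{align}
Let $F$ be a real even polynomial with $F(0)=1$. The same commutators provide a Hermitian local $W$ and an integer $a$ with
\begin{align}
W\Omega=\tfrac12(1-F(H))\,T^a\varphi .
\end{align}
The support and norm of $W$ are bounded in terms of $F$ alone. We take $U=\exp(i\delta\sum_xW_x)$, the sum running over the translates of $W$ inside the sub-chain.

Write $\bra A\ket_\delta=\tr\rho_{(\delta,2\delta,\ldots)}A$. By section 3.1 this is analytic in $\delta$, uniformly in $\ep$. Up to a boundary term $O(1)$, the left-hand side of (\ref{energy}) is $m$ times
\begin{align}
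\bra h\ket_\delta+\delta\bra i[\cH,W]\ket_\delta+\frac{\delta^2}2\sum_x\bra[W_x,[\cH,W]]\ket+O(\delta^3).
\label{three}
\end{align}
The constants depend only on $F$. We evaluate the three terms in turn.

The first term is the even function $E(\delta)=\bra h[\delta,0]\ket$, and $E(0)=0$. From (\ref{deriv}), (\ref{twobody}) and $h(\delta)=h+O(\delta^2)$ we get
\begin{align}
E'(\delta)=-\im\big((1-T(\delta))\varphi,\,h[\delta,0]\Omega\big)=\frac12\int(1-\cos P(\delta))\sin P_0\,dM+O(\delta^2).
\end{align}
With (\ref{equi}) this gives $E''(0)=\int H\sin^2P_0\,dM=\frac12\int H\,dM$. In particular $\int H\,dM\le C$.

For the second term, let $A$ be Hermitian and supported on the sites $1,\ldots,r$. Then $(T^j\varphi,A\Omega)$ is real unless $0<j<r$. For $j\le0$ it is the trace of a product of two Hermitian operators. For $j\ge r$ it equals $((K-\bra K\ket)\Phi_{0^j}\Omega,A\Phi_{0^j}\Omega)$, where $K$ and $A$ act on different tensor factors. Summing (\ref{deriv}) by parts, we obtain
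\begin{align}
\partial_\delta\bra A\ket_\delta\big|_{\delta=0}=-\sum_{j\in\mathbb Z}\im(T^j\varphi,A\Omega).
\label{first}
\end{align}
For $A=i[\cH,W]$ we have $\bra A\ket=0$ and $A\Omega=iHW\Omega$. Thus the second term is $-\frac12\delta^2\sum_j\int\cos(jP_0)H(1-F(H))\,dM+O(\delta^3)$.

The third term is $\delta^2\sum_x\re(W_x\Omega,HW\Omega)=\frac14\delta^2\sum_j\int\cos(jP_0)H(1-F(H))^2dM$.

Using (\ref{equi}) once more, we find that (\ref{three}) equals $e(F)\delta^2+O(\delta^3)$, where
\begin{align}
e(F)=\frac14\sum_{j\in\mathbb Z}\int\cos(jP_0)\,H\,F(H)^2\,dM .
\label{eF}
\end{align}
It remains to find a fixed $F$ with $e(F)\le\pi^2/48+\eta$ along a sequence $\ep\to0$.

\subsection{The weight at low energy}
For an angle $k$ define a measure $\nu_k$ on $[0,\infty)$ by
\begin{align}
\int\psi\,d\nu_k=\frac\pi{8\ell}\sum_\pm\int dM\sum_{\substack{0\le\mu<\ell\\P(\mu)\equiv\pm k\ ({\rm mod}\ 2\pi)}}\psi\big(P'(\mu)/2\big).
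\end{align}
Constant functions $P$ are omitted. The others are strictly increasing by (\ref{harnack}). We take Fourier coefficients in $k$, change variables from $k$ to $\mu$, and use shift invariance. For almost every $k$ this gives
\begin{align}
\int x^{2p}\,d\nu_k(x)=Q_p(k)\equiv\frac14\sum_j\cos(jk)\int\cos(jP_0)\,H^{2p+1}dM .
\end{align}
Only terms with $|j|\le Cp$ occur. For $p=0$ this is (\ref{equi}). For $p\ge1$ it follows from the remark before (\ref{first}), applied with $F(x)=1-x^{2p}$. Since $H^{2p+1}\le H+H^{2p+2}$, (\ref{moments}) implies
\begin{align}
|Q_p(k)|+|Q_p'(k)|\le C^{p+1}(2p)! .
\label{Qbound}
\end{align}

We claim that for small $x_0>0$
\begin{align}
\nu_k([0,x_0))\le\frac{\pi\|\varphi\|^2}{4\ell}+\frac C{\ln(1/x_0)} .
\label{low}
\end{align}
Let $Z$ be the number of points on the circle $\mathbb R/\ell\mathbb Z$ at which $P\equiv k$ and $P'<2x_0$. By (\ref{harnack}), $P$ changes by at most one within distance $L_0=c\ln(1/x_0)$ of such a point. Between two successive such points $P$ increases by at least $2\pi$, so these neighborhoods are disjoint. Their complement consists of $Z$ arcs, at mutual distance at least $2L_0$. On each arc $P$ increases by at least $2\pi-2$. Hence the function $J=|1-e^{iP}|P'$ has integral at least $c$ over each arc, and
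\begin{align}
Z\le1+Z(Z-1)\le1+C\iint_{|\mu-\lam|_\ell\ge2L_0}J(\mu)J(\lam)\,d\mu\,d\lam .
\label{count}
\end{align}
The Schwarz inequality, shift invariance, (\ref{decay}) and (\ref{moments}) give
\begin{align}
\int J(\mu)J(\lam)\,dM\le4\|H^2\varphi\|\,\|(1-T(\mu))(1-T(\lam))\varphi\|\le\frac C{1+|\mu-\lam|_\ell^2}.
\end{align}
Integrating (\ref{count}), we find $\int Z\,dM\le\|\varphi\|^2+C\ell/L_0$. This proves (\ref{low}).

Now let $\ep\to0$ and $k\to0$ together, avoiding the exceptional values of $k$. By (\ref{Qbound}) there is a subsequence along which $\nu_k$ converges weakly, with all moments, to a measure $\nu$. Along it $Q_p(0)\to\int x^{2p}d\nu$ for every $p$. By (\ref{eF}), therefore,
\begin{align}
e(F)\to\int F^2d\nu
\end{align}
for every $F$. From (\ref{low}) and (\ref{ctm}) we obtain
\begin{align}
\nu(\{0\})\le\frac\pi4\cdot\frac\pi{12}=\frac{\pi^2}{48}.
\end{align}
The measure $\nu$ has an exponential moment by (\ref{Qbound}). Even polynomials are thus dense in $L^2$ of the sum of $\nu$ and a unit mass at $0$. Approximate the indicator function of $\{0\}$ by such a polynomial and divide by its value at $0$. This produces $F$ with $F(0)=1$ and $\int F^2d\nu<\pi^2/48+\eta$, which completes the proof of (\ref{energy}).

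\end{document}
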